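\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ext}{\mathcal E xt}
\newenvironment{stat}[2]{\par\medskip\noindent\textsc{#1} #2.-- \itshape}{\par\medskip}
\newcommand{\pf}{\par\noindent\textbf{Proof.} }
\newcommand{\cqfd}{\unskip\nobreak\quad\rule{4pt}{4pt}\par\medskip}

\begin{document}

\begin{center}
{\large\textsc{Multisecant Planes And Curves In Abelian Varieties}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{1. Introduction}

Consider a complex principally polarized abelian variety $(X,\lambda)$ of dimension $g$, a symmetric theta divisor $\Theta$, and the Kummer morphism $K:X\to|2\Theta|^*$. An \emph{$n$-secant} is an $(n-2)$-plane that contains $n$ distinct points of $K(X)$. Jacobians have trisecants, and Prym varieties have quadrisecants ([BD]). These secants are constructed from a curve in $X$ whose class is once or twice the minimal class $\lambda^{g-1}/(g-1)!$.

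For $n=3$, the converse is well understood. Gunning and Welters recovered the curve from a one-dimensional family of trisecants ([G], [W]). Debarre showed, under additional hypotheses, that one trisecant produces such a family ([D1], [D2]), and Krichever proved Welters' conjecture that one trisecant characterizes Jacobians ([K]). For algebraic proofs in the degenerate cases, see [ACP], [HJ] and [MP]. For $n=4$, Grushevsky and Krichever characterized Prym varieties by a symmetric pair of quadrisecants ([GK]).

Debarre proposed in [D3] to view these cases as the first steps of a stratification of the moduli space $\mathcal A_g$, in which multisecants correspond to curves of small class. The results available for arbitrary $n$ start from a one-dimensional family of multisecants ([D3], [A1]), or from $n-2$ multisecants in special position together with a reducedness hypothesis ([A2]). In this article, we obtain a curve from a single multisecant, for every $n$. Our main theorem (5.1) says that \emph{there is an integer $m$, depending only on $n$, with the following property. Suppose that $X$ is simple of dimension $g\ge m$, that $K(a_1),\dots,K(a_n)$ are linearly dependent, and that none of the points $a_i$ and $a_i\pm a_j$ $(i\ne j)$ is torsion. Then $X$ contains an irreducible curve $C$ such that:}
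\begin{itemize}
\item[(i)] \emph{the class of $C$ is at most $m$ times the minimal class,}
\item[(ii)] \emph{the $2n$ points $K(\zeta\pm a_i)$ are linearly dependent whenever $2\zeta\in C$.}
\end{itemize}

The point is that $m$ does not depend on $g$. It follows that $X$ is a quotient of a Jacobian of dimension $O(g)$, and that these varieties depend on $O(g)$ moduli, whereas $\mathcal A_g$ has dimension $g(g+1)/2$. The result is qualitative: the proof gives no value for $m$, so it does not recover the sharp theorems known for $n=3$ and $n=4$.

We differentiate the bilinear identity that expresses the multisecant, and obtain a linear difference equation with $g+1$ independent solutions. We then prove that \emph{any} linear difference equation with many solutions and suitable steps gives rise to a curve (theorem 4.1). A count of degrees shows that its singularities cancel after boundedly many steps; this replaces the explicit identities of [D2] and [K]. Noetherian induction then yields a sheaf that is invariant under a translation up to homogeneous bundles, and $C$ lies in the support of its Fourier transform.

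The idea of killing an obstruction by showing that its support is invariant under a translation comes from [D2]. The link between the Fourier transform and Baker--Akhiezer functions is due to Nakayashiki and Rothstein ([N], [Ro]). Ultraproducts serve to make the bounds uniform, as in [DS].

\section*{2. The set up}

Throughout, $(X,\lambda)$ is a \emph{simple} complex principally polarized abelian variety of dimension $g\ge5$. Every curve in $X$ generates $X$, every non-zero effective divisor is ample, and a proper closed subset that is invariant under a non-torsion translation is empty. Sheaves are coherent. A statement holds \emph{in codimension one} if it holds outside a closed subset of codimension $\ge2$. For $\xi\in H^{2c}(X,\RR)$, we set:
$$\deg\xi=\xi\cdot\lambda^{g-c}/g!\ ,$$
and the degree of a sheaf is that of its first Chern class.

Write $X=V/\Gamma$, with $V=\CC^g$ and $\Gamma=\ZZ^g+\tau\ZZ^g$. Let $\theta$ be Riemann's theta function and let $\Theta$ be its divisor. We denote by $T^x$ the pull-back by $z\mapsto z+x$, and we identify $X$ with $\Pic^0(X)$ by $x\mapsto P_x=\cO_X(T^x\Theta-\Theta)$. For a finite subset $A$ of $X$, let $V_A$ be the set of all $2\zeta$ such that the points $K(\zeta+a)$, for $a\in A$, are linearly dependent. By the addition formula, $x\in V_A$ if and only if:
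$$\sum_{a\in A}c_a\,\theta(z-a)\,\theta(z+a+x)=0\leqno(2.1)$$
identically in $z$, for some constants $c_a$ not all zero.

Let $C$ be an irreducible curve in $X$, with normalization $\widetilde C$. Let $\lambda_C$ be the pull-back of the canonical polarization by the restriction map $X=\Pic^0(X)\to\Pic^0(\widetilde C)$. This nef class is the image of $[C]$ under the natural isomorphism $H_2(X)\simeq H^2(\Pic^0(X))$, which sends the minimal class to $\lambda$. One has $C\cdot\lambda=g\deg\lambda_C$. We say that $C$ has \emph{class at most $m$} if $m\lambda-\lambda_C$ is nef; this is the meaning of (i) above. It implies $C\cdot\lambda\le mg$. When the N\'eron--Severi group is $\ZZ\lambda$, it means that $[C]=m'\lambda^{g-1}/(g-1)!$ for an integer $m'\le m$.

A vector bundle, possibly zero, is \emph{homogeneous} if it is a successive extension of line bundles $P_x$. Let $\Phi$ be the Fourier transform. We use the following results of Mukai ([M], sections 2 and 3). One has $\Phi\circ\Phi=(-1_X)^*[-g]$, and $\Phi$ exchanges translations and tensor products by elements of $\Pic^0(X)$. The functor $R^0\Phi$ is an exact equivalence from sheaves of finite length to homogeneous bundles. If $H$ is homogeneous, $R^i\Phi H$ vanishes for $i<g$ and has finite length for $i=g$. Consequently, kernels and cokernels of morphisms of homogeneous bundles are homogeneous, and a sheaf $F$ is homogeneous as soon as all the $R^i\Phi F$ have finite length.

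\section*{3. Two lemmas on simple abelian varieties}

The first lemma will bound the number of components of a cycle independently of $g$. Its proof is related to Ran's notion of non-degeneracy ([Ra]) and to the lower bounds for curves in [D4].

\begin{stat}{Lemma}{3.1}
Let $Z$ be an irreducible subvariety of $X$. Then $\deg[Z]\ge1$ if $Z$ has codimension $1$, and $\deg[Z]\ge1/40$ if $Z$ has codimension $2$.
\end{stat}

\pf If $Z$ is a divisor, it is ample, so that $Z^g\ge g!$. The Hodge inequality gives $Z\cdot\lambda^{g-1}\ge(Z^g)^{1/g}(\lambda^g)^{1-1/g}\ge g!$.

Assume that $Z$ has codimension $2$. The conormal plane at a smooth point $z$ defines a line in $\bigwedge^2V^*$. Let $p$ be the dimension of the span of these lines. We first show that:
$$p\ge\binom{g-2}{2}\ .\leqno(3.2)$$
The projectivized conormal bundle of the smooth locus of $Z$ has dimension $g-1$. Its natural map $\gamma$ to the projective space of lines in $V^*$ has finite fibers, because no non-zero holomorphic $1$-form on $X$ restricts to zero on a curve. The restriction of $\gamma$ to any subvariety is therefore generically immersive. Hence the locus where $\dim\ker d\gamma\ge j$ has dimension $\le g-1-j$.

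In linear coordinates centered at a general point, $Z$ is the graph of two functions $f_i(u)=\frac12\,{}^tuH_iu+\cdots$ of $u\in\CC^{g-2}$, with $H_1$ and $H_2$ symmetric. The kernels of $d\gamma$ above this point are the kernels of the non-zero linear combinations of $H_1$ and $H_2$. By the dimension estimate for $j=1$ and $j=2$, we may assume that $H_1$ is invertible and that all eigenspaces of $H=H_1^{-1}H_2$ are lines. Every matrix that commutes with $H$ is then a polynomial in $H$.

The $2\times2$ minors of $(\nabla f_1,\nabla f_2)$ are among the Pl\"ucker coordinates of the conormal plane. A linear relation between them gives, in degree $2$, a skew-symmetric matrix $U$ with ${}^tuH_1UH_2u=0$ for all $u$. This means that $H_1UH_2=H_2UH_1$, or that $UH_1$ commutes with $H$. So $U$ is a linear combination of the symmetric matrices $H^jH_1^{-1}$, and $U=0$. This proves (3.2).

Now give $X$ the flat metric with K\"ahler form $\lambda$. Then $\vol(X)=1$ and $\vol(Z)=g(g-1)\deg[Z]$. The class $[Z]$ is the constant $4$-form $\omega=\int_Z\omega_z\,d\!\vol(z)$, where $\omega_z$ is the unit volume form of the normal space at $z$. Define a symmetric endomorphism $S$ of $\bigwedge^2_\RR V$ by $\langle S\xi,\eta\rangle=\omega(\xi\wedge\eta)$. The endomorphism attached in the same way to $\omega_z$ has six non-zero eigenvalues, all equal to $\pm1$. Thus the trace norm of $S$ (the sum of the absolute values of its eigenvalues) is at most $6\vol(Z)$.

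The complex structure induces a symmetric involution $J$ of $\bigwedge^2_\RR V$ that commutes with $S$. The form $\langle J\xi,\eta\rangle$ is the second exterior power of $\lambda$, hence is unimodular on $\bigwedge^2\Gamma$. Since $\omega$ is integral, the symmetric endomorphism $JS$ preserves this lattice. The product of its non-zero eigenvalues is therefore a non-zero integer, and the inequality of the means gives $\operatorname{rank}S\le6\vol(Z)$.

Finally, on bivectors of type $(2,0)$, the Hermitian form $\omega(\xi\wedge\bar\xi)$ is a non-zero multiple of $\int_Z|\pi_z(\xi)|^2d\!\vol(z)$, where $\pi_z$ is a unit Pl\"ucker vector of the conormal plane. Its rank is $p$, hence $\operatorname{rank}S\ge p$. We get $\deg[Z]\ge\frac{(g-2)(g-3)}{12g(g-1)}\ge\frac1{40}$.\cqfd

The second lemma produces the curve.

\begin{stat}{Lemma}{3.3}
Let $t\in X$ be non-torsion, and let $F_1\to F$ and $F_1\to T^tF$ be surjective morphisms of sheaves whose kernels are homogeneous bundles. If $F$ is not a homogeneous bundle, there is an irreducible curve $C\subset X$ such that $c_1(F)-\lambda_C$ is nef and $H^0(F\otimes P_x)\ne0$ for all $x\in C$.
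\end{stat}

\pf Set $G^i=R^i\Phi F$. Then $R^i\Phi(T^tF)=G^i\otimes P$, where $P\in\Pic^0(X)$ is not torsion.

If a sheaf $G$ is isomorphic to $G\otimes P$ on an open set $U$, its support contains no complete irreducible curve $C\subset U$. Indeed, pulling back to $\widetilde C$, dividing by torsion and taking determinants, we would find that $P$ is torsion on $\widetilde C$. But $\Pic^0(X)\to\Pic^0(\widetilde C)$ has finite kernel.

Compare $G^i$ and $G^i\otimes P$ with $R^i\Phi F_1$ by the two long exact sequences. For $i\le g-2$, we get $G^i\simeq G^i\otimes P$. For $i=g$, both are quotients of $R^g\Phi F_1$ by subsheaves of finite length, so they become isomorphic after division by their maximal subsheaves of finite length. For $i=g-1$, they are isomorphic outside a finite set. It follows that $G^i$ has finite length for $i\ne g-1$, and that the support of $G^{g-1}$ has dimension $\le1$. It has dimension $1$ because $F$ is not homogeneous. Let $\sum m_CC$ be the associated effective $1$-cycle.

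The transform of a sheaf of finite length has $c_1=0$. The transform of the direct image of $\cO_{\widetilde C}$ has $c_1=-\lambda_C$, since the determinant of cohomology on a Jacobian is the inverse of the polarization. The inversion formula now gives $c_1(F)=\sum m_C\lambda_C$. Thus $c_1(F)-\lambda_C$ is nef for each component $C$.

If $x\in C$ lies outside the supports of the $G^i$ for $i\ne g-1$, base change gives $H^0(F\otimes P_x)\simeq\operatorname{Tor}_{g-1}(G^{g-1},\CC_x)$. This space is non-zero, because $G^{g-1}$ has depth $\le1$ at $x$, hence projective dimension $\ge g-1$. Semicontinuity takes care of the other points of $C$.\cqfd

\section*{4. The case of a linear difference equation}

A \emph{linearization} of a vector bundle $W$ is a lifting to $W$ of the action by translations of the abstract group $X$. Each element acts holomorphically, but no regularity with respect to the element is required. A linearization identifies $T^xW$ with $W$, so that $X$ acts on the set of subsheaves of $W$.

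\begin{stat}{Theorem}{4.1}
For all positive integers $n$ and $k$, there is an integer $m_0=m_0(n,k)$ with the following property. On a simple principally polarized abelian variety $(X,\lambda)$ of dimension $\ge5$, let $W$ be a linearized homogeneous bundle, let $L$ and $M$ be line bundles with $k\lambda-c_1(L)$ nef, and let $\sigma$ be a non-zero section of $W\otimes L$. Suppose that:
$$\sum_{a\in A}w_a\,T^a\sigma=0\ ,\leqno(4.2)$$
where $A$ is a non-empty set of at most $n$ points of $X$ and each $w_a$ is a non-zero section of $M\otimes T^aL^{-1}$. Assume that:
\begin{itemize}
\item[\rm(i)] no difference of two distinct points of $A$ is torsion,
\item[\rm(ii)] for each $a\in A$ and each non-zero torsion point $t$ of the group generated by $A$, the divisors of $w_a$ and $T^tw_a$ have no common component.
\end{itemize}
Then at least one of the following holds:
\begin{itemize}
\item[\rm(a)] $\sigma$ is a section of $H\otimes L$, for a homogeneous subbundle $H\subset W$ of rank $\le m_0$;
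\item[\rm(b)] there is an irreducible curve $C\subset X$ of class at most $m_0$ such that, for each $x\in C$, one has $\sum w_as_a=0$ for some sections $s_a\in H^0(T^aL\otimes P_x)$ not all zero.
\end{itemize}
\end{stat}

No bound is imposed on $M$ or on the rank of $W$. Hypothesis (ii) is empty when $A$ generates a torsion-free group.

\smallskip
\pf Suppose that the theorem fails for some $n$ and $k$. For each positive integer $\nu$, choose data $X_\nu,W_\nu,\dots$ that satisfy the hypotheses, but neither (a) nor (b) with $m_0=\nu$. Fix a non-principal ultrafilter on the set of indices $\nu$; ``almost all'' refers to it.

Until the end of the proof, a point, subvariety, sheaf or morphism means a sequence of such objects, one on each $X_\nu$. Two sequences are identified if they agree for almost all $\nu$. A geometric assertion about finitely many such objects means that it is true for almost all $\nu$; thus either it or its negation holds. \emph{Constants and the indices $R,j,\dots$ below never depend on $\nu$}, and a finite set has a cardinality independent of $\nu$. For instance, by lemma 3.1, an effective cycle of codimension $1$ or $2$ whose degree is bounded by a constant has a finite set of components.

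With these conventions, $A$ is a finite set. It has at least two elements, by (4.2). Let $\Lambda$ be the group that it generates, and let $\Lambda_0$ be the torsion subgroup of $\Lambda$, which is finite. Let $\Lambda_1\supset\Lambda_0$ consist of the elements of $\Lambda$ that are torsion points of $X_\nu$ for almost all $\nu$, possibly of unbounded order. Both $\Lambda/\Lambda_0$ and $\Lambda/\Lambda_1$ are free of finite rank.

Call a subsheaf $F$ of $W$ \emph{bounded} if there is a constant $c$ such that $c\lambda+c_1(F)$ is nef and $\deg\ch_2(F)\ge-c$.

\begin{stat}{Lemma}{4.3}
For every subsheaf $F$ of $W$, the class $-c_1(F)$ is nef. If moreover $c\lambda+c_1(F)$ is nef, then $\deg\ch_2(F)\le c^2/2$. Translates, finite sums and finite intersections of bounded subsheaves are bounded.
\end{stat}

\pf The filtration of $W$ induces a filtration of $F$ whose non-zero quotients have the form $\mathcal I_{Z_i}(-D_i)\otimes P_{x_i}$, where $Z_i$ has codimension $\ge2$ and $D_i$ is effective, hence nef. Therefore $-c_1(F)=\sum[D_i]$, and:
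$$2\deg\ch_2(F)\le\sum\deg D_i^2\le\deg\Bigl(\sum D_i\Bigr)^2\le c^2\ .$$
These upper bounds, together with the identity $\ch(F+F')+\ch(F\cap F')=\ch(F)+\ch(F')$, give the required lower bounds for $F+F'$ and $F\cap F'$, first for $c_1$ and then for $\ch_2$.\cqfd

Let $N\simeq L^{-1}$ be the image of $\sigma:L^{-1}\to W$. It is bounded, and $\deg N\ge-k$. For a finite subset $S$ of $\Lambda$, we set $N_S=\sum_{s\in S}T^sN$. By an \emph{order}, we mean a total order on the group $\Lambda/\Lambda_0$; elements of $\Lambda$ are compared through their images. The next lemma expresses the cancellation of the singularities of (4.2).

\begin{stat}{Lemma}{4.4}
For each order, there is a finite set $B$ of strictly negative elements of $\Lambda\setminus\Lambda_1$ such that $N\subset N_B$ in codimension one.
\end{stat}

\pf Let $a$ be the largest element of $A$ and set $B_0=(A-a)\setminus\{0\}$. By (i), the elements of $B_0$ are strictly negative and lie outside $\Lambda_1$. By (4.2), one has $N\subset N_{B_0}$ outside the divisor $\Delta$ of $T^{-a}w_a$. The torsion sheaf $N/(N\cap N_{B_0})$ has bounded degree, so its support has a finite set of divisorial components, all contained in $\Delta$. It is enough to find, for each such component $D$, a set $B$ that works at the generic point of $D$.

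We first allow $B$ to meet $\Lambda_1$. Suppose that $N\not\subset N_B$ at the generic point of $D$, for every finite set $B$ of strictly negative elements. Let $S\subset\Lambda$ be finite and let $S^\circ$ be the set of all $s\in S$ such that $s+B_0\subset S$. Build $N_S$ by adding the sheaves $T^sN$, one coset of $\Lambda_0$ at a time, in increasing order. Within a coset, add first all those with $s\in S^\circ$ simultaneously, and then the others one by one.

The simultaneous step has a torsion quotient, whose support contains $T^sD$ for each $s$ involved. These divisors are distinct by (ii), so the degree increases by at least their number (lemma 3.1). At each of the other steps, the quotient is a quotient of the line bundle $T^sN$, hence has degree $\ge-k$. By lemma 4.3:
$$0\ge\deg N_S\ge|S^\circ|-k\,|S\setminus S^\circ|\ .$$
This is false when $S$ is the inverse image of a large cube in the lattice $\Lambda/\Lambda_0$.

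So $N\subset N_B$ at the generic point of $D$, for some finite set $B$ of strictly negative elements. If $t\in B\cap\Lambda_1$, then $T^tN\subset N_{t+B_0}$ outside $T^t\Delta$, and $T^t\Delta$ does not contain $D$, by (ii). We may therefore replace $t$ by the elements of $t+B_0$, which are strictly negative and lie outside $\Lambda_1$.\cqfd

We now treat all orders at once, by a compactness argument in the style of [BS]. For a finite set $Y$, let $RY$ be the set of sums of $R$ elements of $Y$, with $0Y=\{0\}$.

\begin{stat}{Lemma}{4.5}
There are a finite union $Y\subset\Lambda$ of translates of $A$ and an integer $R_0$ such that the sheaves $E_R=N_{RY}$ satisfy:
$$E_{R+1}=\sum_{y\in Y\setminus\Sigma}T^yE_R\quad\hbox{in codimension one,}\leqno(4.6)$$
for every coset $\Sigma$ of $\Lambda_1$ and every $R\ge R_0$.
\end{stat}

\pf The orders form a closed subset of the compact space $\{0,1\}^{\Lambda/\Lambda_0}$, and those for which a given finite set is strictly negative form an open subset. Hence there are finitely many sets $B_1,\dots,B_q$ given by lemma 4.4 such that, for each order, one of them is strictly negative. Set:
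$$Y=A+(B_1\cup\{0\})+\dots+(B_q\cup\{0\})\ .$$
Call $v\in Y$ a \emph{vertex} if its image in $\Lambda\otimes\RR$ is a vertex of the convex hull of the image of $Y$. Choose then an order for which $v\ge y$ for all $y\in Y$, and an index $j$ for which $B_j$ is strictly negative. In any expression of $v$ as an element of the sum above, the term in $B_j\cup\{0\}$ is $0$. Thus $v+B_j\subset Y$, and this set does not meet $v+\Lambda_1$. It follows that $T^vN\subset N_{Y\setminus\Sigma}$ in codimension one if $v\in\Sigma$. The same inclusion is obvious if $v\notin\Sigma$.

Since $\Lambda_0$ is finite, there is an integer $e>0$ such that $ey$ is a sum of $e$ vertices for each $y\in Y$. If $R\ge e|Y|$, a sum of $R+1$ elements of $Y$ repeats some term $e$ times, so it belongs to $v+RY$ for a vertex $v$. This proves (4.6).\cqfd

A \emph{submodule} of $E$ is a family $F=(F_R)_{R\ge0}$ of bounded subsheaves $F_R\subset E_R$ such that $T^yF_R\subset F_{R+1}$ for all $y\in Y$. The quotient $Q=E/F$ is equipped with commuting morphisms $\mu_y:T^yQ_R\to Q_{R+1}$. We write $F\sim F'$ if $F_R=F'_R$ in codimension one for each $R$.

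\begin{stat}{Lemma}{4.7}
Every increasing sequence of submodules is stationary up to $\sim$.
\end{stat}

\pf Order $\NN^Y$ lexicographically. For $\alpha\in\NN^Y$, set $|\alpha|=\sum\alpha_y$, let $T^\alpha$ be the pull-back by the translation by $\sum\alpha_yy$, and set:
$$I_\alpha(F)=N\cap T^{-\alpha}\Bigl(F_{|\alpha|}+\sum_{\beta<\alpha,\ |\beta|=|\alpha|}T^\beta N\Bigr)\ .$$
This is a bounded subsheaf of $N$, which increases with $F$ and with each coordinate of $\alpha$. Let $\ell_\alpha(F)$ be $\infty$ if $I_\alpha(F)=0$. Otherwise, let it be the number of divisorial components of $N/I_\alpha(F)$, counted with multiplicities; it is finite by lemma 3.1. The pairs $(\alpha,j)\in\NN^Y\times\NN$ with $j\ge\ell_\alpha(F)$ are the exponents of a monomial ideal, which increases with $F$. Increasing sequences of monomial ideals are stationary.

If $F\subset F'$ have the same ideal, then $I_\alpha(F)=I_\alpha(F')$ in codimension one for each $\alpha$. The sheaves $T^\alpha(N/I_\alpha(F))$, for $|\alpha|=R$, are the successive quotients of a finite filtration of $E_R/F_R$, and likewise for $F'$. Hence $E_R/F_R\to E_R/F'_R$ is bijective in codimension one.\cqfd

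Say that a quotient $Q=E/F$ is \emph{homogeneous} if, for each large $R$, the sheaf $Q_R$ is isomorphic in codimension one to a homogeneous bundle. Equivalently, for each large $R$, the torsion of $Q_R$ is supported in codimension $\ge2$ and $\overline Q_R=Q_R^{\vee\vee}$ is a homogeneous bundle. We need to control such quotients in codimension two.

\begin{stat}{Lemma}{4.8}
If $Q=E/F$ is homogeneous, then $\Ext^1(Q_R,\cO_X)=0$ for each large $R$.
\end{stat}

\pf We only consider values $R\ge R_0$ for which the condition in the definition holds. The kernel of $Q_R\to\overline Q_R$ and its cokernel $G_R$ are supported in codimension $\ge2$. So $\Ext^1(Q_R,\cO_X)\simeq\Ext^2(G_R,\cO_X)$, and we must show that $G_R$ is supported in codimension $\ge3$ for large $R$. In this proof, a \emph{component} of a sheaf is an irreducible component of codimension $2$ of its support.

Let $F'\subset E_R$ be the inverse image of the torsion of $Q_R$. Then $c_1(F')=c_1(F_R)$ and $\ch_2(G_R)=\ch_2(F')-\ch_2(E_R)$. By lemma 4.3, the degree of this effective class is bounded. By lemma 3.1, each $G_R$ has a finite set of components.

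The morphisms $\mu_y$ act on $\overline Q$ and on $G$. For each coset $\Sigma$ of $\Lambda_1$, the morphism $\bigoplus_{y\in Y\setminus\Sigma}T^y\overline Q_R\to\overline Q_{R+1}$ is generically surjective by (4.6). Its cokernel is a homogeneous bundle, hence is zero. Therefore:
$$G_{R+1}=\sum_{y\in Y\setminus\Sigma}\mu_y(T^yG_R)\ .\leqno(4.9)$$

Choose a homomorphism $h:\Lambda\to\RR$ with kernel $\Lambda_1$, and let $h_1>\dots>h_p$ be its values on $Y$. The stabilizer in $\Lambda$ of an irreducible subvariety $Z$ of codimension $2$ is contained in $\Lambda_1$. Choosing one subvariety in each orbit, we can thus define real numbers $h(Z)$ such that $h(T^sZ)=h(Z)+h(s)$ for all $s\in\Lambda$.

Let $G^j$ be the quotient of $G$ by the images of all the $\mu_y$ with $h(y)>h_j$. We prove by descending induction on $j$ that $G^j_R$ has no component for large $R$; since $G^1=G$, this will finish the proof. By (4.9), one has $G^p_R=0$ for large $R$. Assume the result for $j+1$. For large $R$, each component of $G^j_{R+1}$ is then of the form $T^yZ$, where $Z$ is a component of $G^j_R$ and $h(y)=h_j$. By (4.9), applied to the coset $h^{-1}(h_j)$, it is also of this form with $h(y)\le h_{j+1}$. Starting from the finite set of components for one value of $R$, we get a constant $c$ such that, for all larger $R$, each component $Z$ of $G^j_R$ satisfies:
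$$Rh_j-c\le h(Z)\le Rh_{j+1}+c\ .$$
This is impossible for large $R$.\cqfd

The module $E$ itself is not homogeneous. Otherwise, for some $R$, a translate of $\overline E_R$ would be a homogeneous subbundle of $W$ of rank $\le|RY|$ containing $N$, and (a) would hold with $m_0=\nu$ for almost all $\nu$. By lemma 4.7, there is therefore a submodule $F$ such that $Q=E/F$ \emph{is not homogeneous, but $E/F'$ is homogeneous whenever $F'\supset F$ and $F'\not\sim F$.} We fix this $Q$.

\begin{stat}{Lemma}{4.10}
There are elements $u$ and $v$ of $Y$, with $u-v\notin\Lambda_1$, such that $\mu_u$ and $\mu_v$ are injective on $Q$ in codimension one and have homogeneous cokernels.
\end{stat}

\pf Let $y\in Y$. The submodules $F^{(j)}_R=E_R\cap T^{-jy}F_{R+j}$ increase with $j$, and $F^{(j)}/F$ is the kernel of $\mu_y^j$. Choose $j\ge1$ such that $F^{(j)}\sim F^{(2j)}$. Set $F'=F^{(j)}$ and $F''_R=F_R+T^{jy}E_{R-j}$, where $E_R=0$ for $R<0$. Then $F''/F$ is the image of $\mu_y^j$. The choice of $j$ gives $F'\cap F''\sim F$, so that the sequence:
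$$0\to Q\to E/F'\oplus E/F''\to E/(F'+F'')$$
is exact in codimension one.

If neither $F'$ nor $F''$ were equivalent to $F$, the three quotients on the right would be homogeneous. So would $Q$, because a morphism of bundles defined in codimension one extends to $X$. Hence, in codimension one, either $\mu_y$ is injective or $\mu_y^j=0$.

Suppose that the second case occurs for all $y$ outside some coset of $\Lambda_1$. Iterating (4.6), we find that $Q_R=0$ in codimension one for large $R$, which is excluded. So there are $u$ and $v$, in different cosets, such that $\mu_u$ and $\mu_v$ are injective and non-zero in codimension one. Their cokernels are homogeneous by the choice of $F$.\cqfd

Let $Q'$ be the cokernel of $\mu_u$ and let $R$ be large. In the exact sequence:
$$T^uQ_R\to Q_{R+1}\to Q'_{R+1}\to0\ ,$$
the kernel of the first morphism and the torsion of the last term are supported in codimension $\ge2$. The torsion subsheaves of $T^uQ_R$ and $Q_{R+1}$ therefore have the same divisorial support. The same holds for $v$, so this support is invariant under $u-v$, hence empty. Since $Q$ is not homogeneous, we can now fix a large $R$ such that $Q_R^\vee$ is not a homogeneous bundle. By lemma 4.8, the dual sequence:
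$$0\to(Q'_{R+1})^\vee\to Q_{R+1}^\vee\to T^uQ_R^\vee\to0$$
is exact on the whole of $X$, and its first term is a homogeneous bundle. There is a similar sequence for $v$.

Lemma 3.3 gives an irreducible curve $C$ such that $c_1(Q_R^\vee)-\lambda_C$ is nef and $\operatorname{Hom}(Q_R,P_x)\ne0$ for all $x\in C$. Let $c$ be a constant such that $c\lambda+c_1(E_R)$ is nef. Since $c_1(Q_R^\vee)=c_1(F_R)-c_1(E_R)$ and $-c_1(F_R)$ is nef, the curve $C$ has class at most $c$.

For each $x\in C$, we have a non-zero morphism $E_R\to Q_R\to P_x$. The set $RY$ is a union of translates of $A$, and $P_x$ is invariant under translations. Hence there is a non-zero morphism $\varphi:N_A\to P_x$. The sections $s_a=\varphi\circ T^a\sigma$ of $T^aL\otimes P_x$ are not all zero, and (4.2) gives $\sum w_as_a=0$. Thus (b) holds with $m_0=\nu$ for almost all $\nu$. This contradiction proves the theorem.\cqfd

\section*{5. The case of a multisecant}

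We can now prove the result announced in the introduction.

\begin{stat}{Theorem}{5.1}
For each integer $n\ge3$, there is an integer $m=m(n)$ with the following property. Let $(X,\lambda)$ be a simple complex principally polarized abelian variety of dimension $g\ge m$, and let $a_1,\dots,a_n$ be points of $X$ such that:
\begin{itemize}
\item[\rm(i)] the points $K(a_1),\dots,K(a_n)$ are linearly dependent,
\item[\rm(ii)] none of the points $a_i$ and $a_i\pm a_j$, for $i\ne j$, is torsion.
\end{itemize}
Then $V_{\{\pm a_1,\dots,\pm a_n\}}$ contains an irreducible curve of class at most $m$.
\end{stat}

\pf Take $m=\max(5,m_0(2n,1))$. Lift the $a_i$ to $V$. By (2.1), there are constants $c_i$, not all zero, such that the function:
$$f(z)=\sum_ic_i\,\theta(z+a_i)\,\theta(z-a_i)$$
vanishes identically. Since $V_A$ increases with $A$, we may discard the indices for which $c_i=0$. Let $A$ be the set of the remaining points $\pm a_i$.

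Let $\ell:V\to V^*$ be the $\RR$-linear map defined by $\ell(p+\tau q)=-2\pi i\,{}^tq\,dz$, for $p,q\in\RR^g$. For $\gamma\in\Gamma$, one has $d\log\theta(z+\gamma)=d\log\theta(z)+\ell(\gamma)$. Let the group $V$ act on $V\times(V^*\oplus\CC)$ by:
$$v\cdot(z,\xi,c)=(z+v,\ \xi+c\,\ell(v),\ c)\ .$$
The quotient by $\Gamma$ is a linearized homogeneous bundle $W$ on $X$, which is an extension:
$$0\to V^*\otimes\cO_X\to W\to\cO_X\to0\ .$$
The pair $\sigma=(d\theta,\theta)$ is a section of $W(\Theta)$, and:
$$(T^a\sigma)(z)=\bigl(d\theta(z+a)-\theta(z+a)\ell(a),\ \theta(z+a)\bigr)\ .$$
Since $\ell(-a)=-\ell(a)$, we get:
$$\sum_ic_i\bigl(\theta(z-a_i)\,T^{a_i}\sigma+\theta(z+a_i)\,T^{-a_i}\sigma\bigr)=(df,2f)=0\ .\leqno(5.2)$$
This is an equation of type (4.2), with $L=\cO_X(\Theta)$, $M=\cO_X(2\Theta)$ and $w_{\pm a_i}=c_i\theta(z\mp a_i)$. Hypothesis (i) of theorem 4.1 follows from our hypothesis (ii). Hypothesis (ii) of that theorem holds because $\Theta$ is irreducible and is not invariant under any non-zero translation.

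Let $H$ be a homogeneous subbundle of $W$ such that $\sigma$ is a section of $H(\Theta)$. We claim that $H=W$. The morphism $H\to\cO_X$ is non-zero, hence surjective. Its kernel is a homogeneous subbundle of $V^*\otimes\cO_X$, hence is $U\otimes\cO_X$ for a subspace $U$ of $V^*$. Let $v\in V$ be orthogonal to $U$. Evaluation at $v$ extends from $V^*\otimes\cO_X$ to a morphism $W\to\cO_X$ that vanishes on $H$. This morphism has the form $(z,\xi,c)\mapsto\xi(v)-c\,\psi(z)$, where $\psi$ is an entire function such that $\psi(z+\gamma)=\psi(z)+\ell(\gamma)(v)$ for all $\gamma\in\Gamma$. The derivatives of $\psi$ are periodic, so $\psi$ is affine. Its linear part is $\CC$-linear and vanishes on $\ZZ^g$, hence is zero. Thus $\ell(\gamma)(v)=0$ for all $\gamma$, and $v=0$. This proves the claim.

Since $W$ has rank $g+1>m$, conclusion (a) of theorem 4.1 is excluded, and (b) holds. The space $H^0(T^aL\otimes P_x)$ is spanned by $\theta(z+a+x)$. So the relation in (b) is of the form (2.1), and $C\subset V_A$.\cqfd

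\begin{stat}{Corollary}{5.3}
Under the hypotheses of theorem 5.1, $X$ is a quotient of the Jacobian of a smooth curve of genus $\le9m^2g$. An irreducible subvariety of $\mathcal A_g$ whose very general point satisfies these hypotheses has dimension $\le27m^2g$.
\end{stat}

\pf As in [D4], we bound the genus in terms of the degree. The system $|3\Theta|$ embeds $C$ as a curve of degree $d\le3mg$, spanning a projective space of dimension $r$. For general $u\in X$, the pull-back of $T^u\Theta$ to $\widetilde C$ is contained in a hyperplane section, by the theorem of the square. The classes of these divisors form a family of dimension $g$, and a hyperplane section contains only finitely many effective divisors. Hence $r\ge g$. By Castelnuovo's bound, the genus of $\widetilde C$ is at most $d^2/(2r-2)\le9m^2g$. Since $C$ generates $X$, the first assertion follows.

Given a subvariety as in the statement, the curves $\widetilde C$ and their maps to $X$ spread out over a finite cover of a dense open subset. A Jacobian has only countably many principally polarized quotients, so the resulting map to the moduli space of curves has finite fibers. This gives the second assertion.\cqfd

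\section*{6. Complements}

We end with two more applications of theorem 4.1. The first shows that the bilinear form of the multisecant identity plays no role in the existence of the curve. The degree of the algebraic relation need not even be bounded.

\begin{stat}{Theorem}{6.1}
For all $n$ and $k$, there is an integer $m$ with the following property. Let $(X,\lambda)$ be simple of dimension $g>m$, and let $f$ be a non-constant rational function on $X$, with polar divisor $D$, such that $k\lambda-[D]$ is nef. Let $a_1,\dots,a_n$ be distinct points that generate a torsion-free subgroup of $X$. If the functions $f(z+a_i)$ are algebraically dependent over $\CC$, then $X$ contains an irreducible curve of class at most $m$.
\end{stat}

\pf Take $m=\max(5,m_0(n,2k))$, $W=\Omega^1_X$, $L=\cO_X(2D)$ and $\sigma=df$. The forms $T^{a_i}df$ are linearly dependent over $\CC(X)$. Clearing denominators and discarding zero terms, we get an equation (4.2) to which theorem 4.1 applies. In case (a), $df$ would take its values in a fixed proper subspace of $V^*$. Then $f$ would be invariant under a non-trivial one-parameter subgroup. Such a subgroup is Zariski dense, so $f$ would be constant. Hence (b) holds.\cqfd

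The second application is a finite version of the criteria of [G], [W] and [D3], in which the one-dimensional family is replaced by a bounded number of points.

\begin{stat}{Theorem}{6.2}
For each $n$, there is an integer $m$ with the following property. Let $(X,\lambda)$ be simple of dimension $\ge5$, and let $A$ be a set of $n$ points of $X$ that are linearly independent over $\ZZ$. If $V_A$ has more than $m$ points, it contains an irreducible curve of class at most $m$.
\end{stat}

\pf Let $m_0=m_0(n,1)$ and $m=2^nm_0$. Choose a relation (2.1) for each $x\in V_A$. There are $m_0+1$ points $x$ for which the non-zero coefficients are indexed by the same subset $A'$ of $A$.

The automorphisms of $P_x$ that cover translations form a commutative extension of $X$ by the divisible group $\CC^*$. Hence $P_x$ has a linearization. Since the points of $A'$ are independent, multiplying it by a character of $X$ rescales the isomorphisms $T^aP_x\simeq P_x$, for $a\in A'$, by arbitrary non-zero constants. We may thus write (2.1) as:
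$$\sum_{a\in A'}\theta(z-a)\,T^a\sigma_x=0\ ,$$
where $\sigma_x$ is the section $\theta(z+x)$ of $P_x(\Theta)$. Apply theorem 4.1 to the direct sum $W$ of these $m_0+1$ line bundles and to $\sigma=(\sigma_x)$. The $P_x$ are pairwise non-isomorphic, so the homogeneous subbundles of $W$ are the partial sums, and (a) is excluded. By (b), the set $V_{A'}\subset V_A$ contains an irreducible curve of class at most $m_0$.\cqfd

\begin{center}\textsc{References}\end{center}
{\parindent=0pt\parskip=2mm\everypar{\hangindent=1cm}

[A1] J. A. Aburto: \emph{Secants to the Kummer variety and the minimal cohomological class}, arXiv:2305.02943.

[A2] J. A. Aburto: \emph{A curve of secants to the Kummer variety from degenerate points}, arXiv:2603.12393.

[ACP] E. Arbarello, G. Codogni, G. Pareschi: \emph{Characterizing Jacobians via the KP equation and via flexes and degenerate trisecants to the Kummer variety: an algebro-geometric approach}, J. Reine Angew. Math. \textbf{777} (2021), 251--271.

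[BD] A. Beauville, O. Debarre: \emph{Sur le probl\`eme de Schottky pour les vari\'et\'es de Prym}, Ann. Scuola Norm. Sup. Pisa \textbf{14} (1987), 613--623.

[BS] R. Bieri, R. Strebel: \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. \textbf{41} (1980), 439--464.

[D1] O. Debarre: \emph{Trisecant lines and Jacobians}, J. Alg. Geom. \textbf{1} (1992), 5--14.

[D2] O. Debarre: \emph{Trisecant lines and Jacobians, II}, Compositio Math. \textbf{107} (1997), 177--186.

[D3] O. Debarre: \emph{Vers une stratification de l'espace des modules des vari\'et\'es ab\'eliennes principalement polaris\'ees}, in Complex Algebraic Varieties (Bayreuth, 1990), Lecture Notes in Math. \textbf{1507}, Springer, 1992, 71--86.

[D4] O. Debarre: \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France \textbf{122} (1994), 343--361.

[DS] L. van den Dries, K. Schmidt: \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.

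[GK] S. Grushevsky, I. Krichever: \emph{Integrable discrete Schr\"odinger equations and a characterization of Prym varieties by a pair of quadrisecants}, Duke Math. J. \textbf{152} (2010), 317--371.

[G] R. C. Gunning: \emph{Some curves in abelian varieties}, Invent. Math. \textbf{66} (1982), 377--389.

[HJ] S. Huang, Z. Jiang: \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.

[K] I. Krichever: \emph{Characterizing Jacobians via trisecants of the Kummer variety}, Ann. of Math. (2) \textbf{172} (2010), 485--516.

[MP] F. Meng, M. Popa: \emph{The generic vanishing conjecture and singularities of theta divisors}, arXiv:2611.24361.

[M] S. Mukai: \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

[N] A. Nakayashiki: \emph{Structure of Baker--Akhiezer modules of principally polarized abelian varieties, commuting partial differential operators and associated integrable systems}, Duke Math. J. \textbf{62} (1991), 315--358.

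[Ra] Z. Ran: \emph{On subvarieties of abelian varieties}, Invent. Math. \textbf{62} (1981), 459--479.

[Ro] M. Rothstein: \emph{Sheaves with connection on abelian varieties}, Duke Math. J. \textbf{84} (1996), 565--598.

[W] G. Welters: \emph{A criterion for Jacobi varieties}, Ann. of Math. (2) \textbf{120} (1984), 497--504.
\par}

\end{document}
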